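\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\var}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm U}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{On tensor products of semipositive vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Call a holomorphic vector bundle $E$ semipositive if $O_{\bP E}(1)$ has a smooth
hermitian metric of semipositive curvature. We prove that over a compact complex
manifold the tensor product of semipositive bundles is semipositive. This settles
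the semidefinite counterpart of a question of Kobayashi on Finsler metrics. We also
define a fiberwise tensor product of continuous Finsler metrics that extends the
hermitian one and preserves seminegative curvature. It is the largest product with
these two properties, and for factors of equal rank $r\ge7$ no such product
preserves convexity.
\end{abstract}
\maketitle

\section{Introduction}

Hermitian metrics on two vector bundles induce one on the tensor product, and the
curvatures add. This paper is about doing the same with Finsler metrics.

Let $E\to S$ be a holomorphic vector bundle over a compact complex manifold, and
$\bP E$ the manifold of hyperplanes in its fibers. One calls $E$ ample, semiample,
or nef when the line bundle $O_{\bP E}(1)$ is. Likewise we call $E$
\emph{semipositive} if $O_{\bP E}(1)$ has a smooth hermitian metric of semipositive
curvature. Such a metric amounts to a smooth plurisubharmonic Finsler metric on
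$E^*$, whose unit balls are pseudoconvex but need not be convex.

Hartshorne proved algebraically that tensor products of ample bundles are ample
\cite{H66}. Kobayashi, who characterized ampleness by Finsler metrics, asked for a
differential geometric proof \cite{K75}. According to the account of this question
in \cite[section 1]{W23}, Ben Abdesselem treated the case of one globally generated
factor, and Demailly's results on Finsler metrics on symmetric powers
\cite[Theorem 5.6, Corollary 5.7]{D99} can be regarded as an answer. For convex
Finsler metrics the injective tensor norm will do, as Wu shows in \cite{W23}. But
the general case cannot be reduced to the convex one, still less to the hermitian
one. There are ample bundles with no Griffiths semipositive metric \cite{DX26,O26},
and even ample bundles whose duals have no smooth, convex, plurisubharmonic Finsler
metric \cite{LW26}.

Semipositivity lies between semiampleness and nefness, and both of these pass to
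tensor products \cite{LN16,DPS94}. To our knowledge, whether semipositivity does has
been open, also for projective $S$. Here there is no algebraic theorem to fall back
on. Nor is there curvature to spare, while the usual ways of smoothing a metric
consume some. We will show that the answer is nevertheless affirmative.

Fiberwise constructions that turn a Finsler metric into a single hermitian metric
were studied by Lempert, who proved that functorial ones cannot preserve the sign of
curvature \cite{L26}. We keep all hermitian majorants of the two given metrics,
and take the infimum of their tensor products. The result is plurisubharmonic and
continuous. Smoothness takes more work. For each $k$ we form another infimum, which
turns out to be smooth near the tensors of rank $k$, and then combine these so that
each matters only where it is smooth. The next section has the precise statements.

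\section{Conventions, and the theorems}

A Finsler metric on a finite dimensional complex vector space $V$ will mean a
continuous function $f:V\to[0,\infty)$, positive away from $0$, such that
$f(\lambda v)=|\lambda|f(v)$ for $\lambda\in\bC$. It is hermitian if it is the norm
of an inner product, convex if it is a norm, and pseudoconvex if it is
plurisubharmonic. Hermitian metrics $h$ on $V$ and $h'$ on $W$ induce the usual
hermitian metric $h\otimes h'$ on $V\otimes W$, which increases with $h$ and $h'$.

A Finsler metric on a holomorphic vector bundle $E\to S$ is a continuous function
$F$ on $E$ whose restrictions $F_s=F|E_s$ are Finsler metrics. We call $F$ smooth if
it is $C^\infty$ away from the zero section; seminegative if $\log F$, or
equivalently $F$, is plurisubharmonic on $E$; and negative if it is smooth and $F^2$
is strongly plurisubharmonic away from the zero section. The complements of the zero
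sections in $E^*$ and $O_{\bP E}(-1)$ are the same, so $E$ is semipositive if and
only if $E^*$ has a smooth seminegative Finsler metric.

\begin{thm}
Let $S$ be a complex manifold with a smooth plurisubharmonic exhaustion function,
for example a compact or a Stein manifold. If holomorphic vector bundles $E,E'$ over
$S$ have smooth seminegative Finsler metrics, then so has $E\otimes E'$. If in
addition one of the given metrics is negative, then $E\otimes E'$ has a negative
Finsler metric.
\end{thm}

The duals of symmetric, exterior, and other Schur powers of $E$ are subbundles of
tensor powers of $E^*$. Hence we obtain

\begin{cor}
Over a compact complex manifold, tensor products of semipositive vector bundles are
semipositive, and so are all nonzero Schur powers of a semipositive bundle.
\end{cor}

The metric of Theorem 2.1 depends on choices. If continuity is enough, there is a
canonical metric, over any base. For Finsler metrics $f$ on $V$ and $g$ on $W$ put
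\begin{equation}
(f\boxtimes g)(t)=\inf\big\{(h\otimes h')(t):\ h\ge f\text{ and }h'\ge g
\text{ are hermitian}\big\},\qquad t\in V\otimes W.
\end{equation}
For metrics $F,G$ on bundles, define $F\boxtimes G$ fiber by fiber. When $F,G$ are
hermitian, clearly $F\boxtimes G=F\otimes G$.

\begin{thm}
If $F,G$ are Finsler metrics on holomorphic vector bundles $E,E'$ over a complex
manifold, then $F\boxtimes G$ is a Finsler metric on $E\otimes E'$, and
$(F\boxtimes G)(v\otimes w)=F(v)G(w)$. If $F$ and $G$ are seminegative, so is
$F\boxtimes G$.
\end{thm}

To compare $\boxtimes$ with other possible products, fix $r,q$, and fix one of two
classes of Finsler metrics, the convex or the pseudoconvex ones. Suppose $T$ assigns
to metrics $f$ on $\bC^r$ and $g$ on $\bC^q$ of this class a Finsler metric $T(f,g)$
on $\bC^r\otimes\bC^q$. We say $T$ is \emph{admissible} if $T(h,h')=h\otimes h'$ for
hermitian $h,h'$, and if
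\[
(z,t)\mapsto T(F_z,G_z)(t)
\]
is plurisubharmonic whenever $F,G$ are seminegative metrics on the trivial bundles
of rank $r,q$ over a disc, with all $F_z,G_z$ in the class. By Theorem 2.3,
$\boxtimes$ is admissible.

\begin{thm}
Let $T$ be admissible.

(a) $T(f,g)\le f\boxtimes g$ for all $f,g$ in the class.

(b) If $r=q\ge7$, there are convex $f,g$ for which $T(f,g)$ is not convex.
\end{thm}

Thus a product that extends the hermitian one and respects curvature leads to
nonconvex metrics even if one starts with norms. We do not know if the bound $7$ is
optimal, nor if Theorem 2.1 holds without the exhaustion function.

\section{Two sources of plurisubharmonic functions}

Both results in this section are known. The first is a case of Loeb's extension of
Kiselman's minimum principle \cite{Ki78,Lo85}. We include a proof by matrix
factorization, a standard tool in the interpolation of hermitian norms, see
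\cite{CS93}.

\begin{lem}
Let $M$ be a complex manifold, $\Gamma=\GL(\bC^r)\times\GL(\bC^q)$, and
$K=\U(r)\times\U(q)$. Suppose $\psi:M\times\Gamma\to\bR$ is continuous and
plurisubharmonic, and $\psi(x,\gamma\kappa)=\psi(x,\gamma)$ for $\kappa\in K$. If
$u(x)=\inf_\Gamma\psi(x,\cdot)$ is finite, then it is plurisubharmonic.
\end{lem}

\begin{proof}
As an infimum of continuous functions, $u$ is upper semicontinuous. Let $x$ map a
neighborhood of the closed unit disc holomorphically to $M$, and let $\varphi$ be a
continuous function on the unit circle, $\varphi>u\circ x$. Writing $\int$ for the
mean over the circle, we need to show $u(x(0))\le\int\varphi$.

By compactness there is a $\Gamma$ valued step function $\gamma$ on the circle with
$\psi(x,\gamma)<\varphi$. Since $\Gamma$ is connected, we can replace its jumps by
fixed paths, traversed over very short arcs. Given $\var>0$, this produces a
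continuous $\gamma=(A,B)$ such that $\int\psi(x,\gamma)<\int\varphi+\var$.

Approximate $(AA^*)^{-1}$ uniformly by positive definite matrix trigonometric
polynomials. By the matrix Fej\'er--Riesz theorem \cite{R58} these can be written on
the circle as $C_j^*C_j$, with matrix polynomials $C_j$ that are invertible on the
closed disc. Then $A_j=C_j^{-1}$ satisfy $A_jA_j^*\to AA^*$ uniformly on the circle.
Choose $B_j$ similarly. As $\psi$ depends on $A,B$ only through $AA^*$ and $BB^*$,
\[
u\big(x(0)\big)\le\psi\big(x(0),A_j(0),B_j(0)\big)\le\int\psi(x,A_j,B_j)
\to\int\psi(x,\gamma)<\int\varphi+\var.\qedhere
\]
\end{proof}

Next, a Finsler metric $F$ on $E\to S$ can be used to measure decomposable
$k$-vectors. For linearly independent $v_1,\dots,v_k\in E_s$ let
\begin{equation}
F^{(k)}(v_1\wedge\dots\wedge v_k)=
\Big(\vol\Big\{\lambda\in\bC^k:F\Big(\sum\lambda_iv_i\Big)<1\Big\}\Big)^{-1/2}.
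\end{equation}
By the change of variables formula this depends only on
$\omega=v_1\wedge\dots\wedge v_k$, and $F^{(k)}(c\omega)=|c|F^{(k)}(\omega)$.

\begin{lem}
If $F$ is smooth and seminegative, then $\log F^{(k)}(v_1\wedge\dots\wedge v_k)$ is a
smooth plurisubharmonic function on the manifold of $k$-frames $(v_1,\dots,v_k)$
in $E$.
\end{lem}

\begin{proof}
The volume in (3.1) is a constant times the integral of $F(\sum\lambda_iv_i)^{-2k}$
over the sphere $|\lambda|=1$, whence smoothness. For the rest we use Berndtsson's
theorem \cite[Theorem 1.1]{B06}: if $\Omega\subset\bC^n\times\bC^k$ is a pseudoconvex
domain and $K_y$ is the Bergman kernel of its slice over $y\in\bC^n$, then
$\log K_y(\lambda,\lambda)$ is plurisubharmonic on $\Omega$ or identically $-\infty$.
Let $y=(v_1,\dots,v_k)$ vary in a coordinate ball, and define $\Omega$ by
$F(\sum\lambda_iv_i)<1$. This domain is pseudoconvex. Its slices are bounded and
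balanced, so $K_y(0,0)$ is the reciprocal of their volume.
\end{proof}

\section{Proof of Theorem 2.3}

All claims are local, so let $E=S\times\bC^r$ and $E'=S\times\bC^q$. Here and in the
next section we view elements of $\bC^r\otimes\bC^q$ as $r\times q$ matrices, so that
$(A\otimes B)\tau=A\tau B^{\mathsf T}$. Euclidean norms are denoted $|\ |$. For a
Finsler metric $f$ on $\bC^r$ and an $r\times r$ matrix $A$ write
$\|A\|_f=\max_{|x|=1}f(Ax)$. The hermitian majorants of $f$ are the metrics
$v\mapsto|A^{-1}v|$ with $A$ invertible and $\|A\|_f\le1$. Therefore
\begin{equation}
(f\boxtimes g)(t)=\inf_{(A,B)\in\Gamma}\|A\|_f\,\|B\|_g\,\big|(A\otimes B)^{-1}t\big|.
\end{equation}

It is clear from (2.1) that $f\boxtimes g$ is homogeneous and upper semicontinuous.
It is positive away from $0$, since $f,g\ge c|\ |$ implies
$f\boxtimes g\ge c^2|\ |$. We claim that
\begin{equation}
\{f\boxtimes g\le1\}=\big\{(A\otimes B)\tau:\ \|A\|_f\le1,\ \|B\|_g\le1,\ |\tau|\le1\big\},
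\end{equation}
where now $A,B$ may be singular. The set on the right is compact, and so by (4.1) it
contains the set on the left. Conversely, let $t=(A\otimes B)\tau$ be as on the
right. After an orthogonal projection we can assume
$\tau\in(\ker A)^\perp\otimes(\ker B)^\perp$. There are invertible matrices
arbitrarily close to $A$ that agree with $A$ on $(\ker A)^\perp$, and similarly for
$B$. Substituting them in (4.1) gives $(f\boxtimes g)(t)\le1$.

By (4.2) and homogeneity $f\boxtimes g$ is lower semicontinuous as well. Moreover,
if $f(v)=g(w)=1$, then $Ax=x_1v$, $By=y_1w$, and $\tau=e_1\otimes e_1$ in (4.2) show
$(f\boxtimes g)(v\otimes w)\le1$. The opposite inequality is immediate from (2.1).

Given $s_0\in S$ and $\var>0$, for $s$ near $s_0$ we have
$e^{-\var}F_{s_0}\le F_s\le e^\var F_{s_0}$, and the same for $G$. Hence
$F_s\boxtimes G_s$ is within a factor $e^{2\var}$ of $F_{s_0}\boxtimes G_{s_0}$. It
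follows that $F\boxtimes G$ is continuous, and so a Finsler metric.

Finally, if $F,G$ are seminegative, then
\[
\log\|A\|_{F_s}+\log\|B\|_{G_s}+\log\big|(A\otimes B)^{-1}t\big|
\]
is a continuous plurisubharmonic function of $(s,t,A,B)$, $t\neq0$, invariant under
the right action of $K$. By (4.1) and Lemma 3.1, $\log(F\boxtimes G)$ is
plurisubharmonic away from the zero section. As it tends to $-\infty$ there, it is
plurisubharmonic everywhere. \qed

\section{Near tensors of a given rank}

In this section $F,G$ are smooth seminegative metrics on bundles $E,E'\to S$ of rank
$r,q$, and $1\le k\le\min(r,q)$. The tensors of rank exactly $k$ form a locally
closed submanifold $R_k\subset E\otimes E'$.

For a matrix $\tau$ let $D_k(\tau)$ be the product of its $k$ largest singular
values. This is the operator norm of $\Lambda^k\tau$. It is also the maximum of
$|\det(\alpha^*\tau\beta)|$ over matrices $\alpha,\beta$ with $k$ orthonormal
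columns. In local trivializations of $E,E'$ put, for $A\in\GL(\bC^r)$,
\[
N_F(s,A)=\max\big\{F_s^{(k)}(Ax_1\wedge\dots\wedge Ax_k):\
x_1,\dots,x_k\in\bC^r\text{ orthonormal}\big\},
\]
and define $N_G(s,B)$ in the same way. For $t$ in the fiber over $s$ let
\begin{equation}
\begin{aligned}
\psi_k(t,A,B)&=\log N_F(s,A)+\log N_G(s,B)+\log D_k\big((A\otimes B)^{-1}t\big),\\
u_k(t)&=\frac1k\inf_{(A,B)\in\Gamma}\psi_k(t,A,B).
\end{aligned}
\end{equation}
A change of trivializations is absorbed by a left translation of $(A,B)$. Hence
$u_k$ is defined on all of $E\otimes E'$, with values in $[-\infty,\infty)$. It
satisfies $u_k(\lambda t)=u_k(t)+\log|\lambda|$.

\begin{lem}
The function $u_k$ is plurisubharmonic. Locally over $S$ there is a constant $C$
such that
\begin{equation}
\log D_k(t)-C\le ku_k(t)\le\log D_k(t)+C.
\end{equation}
\end{lem}

\begin{proof}
The upper bound comes from taking $A,B$ to be identity matrices. Locally
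$F^{(k)}(\omega)\ge c|\omega|$ with some $c>0$, so that $N_F(s,A)\ge cD_k(A)$, and
similarly for $G$. The lower bound then follows from
\[
D_k(t)\le D_k(A)\,D_k(B)\,D_k\big((A\otimes B)^{-1}t\big).
\]

On the open set where the rank of $t$ is at least $k$, the function $\psi_k$ is
finite, continuous, and right $K$ invariant. Each of its three terms is a maximum of
plurisubharmonic functions, the first two by Lemma 3.2. Thus by Lemma 3.1 $u_k$ is
plurisubharmonic on this set. At the remaining points it equals and tends to
$-\infty$, by (5.2).
\end{proof}

The main point of the paper is the following.

\begin{lem}
The function $u_k$ is smooth in an open neighborhood of $R_k$.
\end{lem}

\begin{proof}
We will write down a smooth function near a given $t_0\in R_k$, find $A,B$ at which
$\psi_k$ takes this value, and then check that these $A,B$ minimize. We work in local
trivializations.

First we associate with each $k$ dimensional subspace $P\subset E_s$ a complement.
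Let $\omega$ span $\Lambda^kP$. There is a unique endomorphism $\Pi$ of $E_s$ such
that for all endomorphisms $X$
\begin{equation}
\frac d{d\var}\Big|_{\var=0}\log F^{(k)}\big((\Lambda^ke^{\var X})\omega\big)
=\re\tr(\Pi X),
\end{equation}
$\var$ being a real variable. If $XP\subset P$, the left hand side is $\re\tr(X|P)$.
Applied to the $X$ that vanish on $P$, this shows that the range of $\Pi$ lies in
$P$. Applied next to all $X$ with $XP\subset P$, it shows that $\Pi|P$ is the
identity. So $\Pi$ is a projection on $P$. Its kernel $P^\sharp$ depends smoothly on
$(s,P)$. In the same way $G$ determines complements $Q^\sharp$ of $k$ dimensional
subspaces $Q\subset E'_s$.

Any $t_1\in R_k$ can be written $t_1=\sum_{i=1}^kv_i\otimes w_i$. The spans $P$ of the
$v_i$ and $Q$ of the $w_i$ depend only on $t_1$, and so does the number
\[
\nu(t_1)=F^{(k)}(v_1\wedge\dots\wedge v_k)\,G^{(k)}(w_1\wedge\dots\wedge w_k).
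\]
Locally on $R_k$ the $v_i,w_i$ can be chosen smoothly, so $\nu$ is smooth. Within
the fiber over $s$, the tangent space to $R_k$ at $t_1$ is
$P\otimes E'_s+E_s\otimes Q$, and $P^\sharp\otimes Q^\sharp$ is complementary to it.
By the inverse function theorem every $t\in E\otimes E'$ near $t_0$ has a
decomposition
\[
t=t_1+t_2,\qquad t_1\in R_k,\quad t_2\in P^\sharp\otimes Q^\sharp,
\]
where $P,Q$ are those of $t_1$, the tensors $t_1,t_2$ depend smoothly on $t$, and
$t_2=0$ when $t=t_0$. The lemma will follow once we prove that near $t_0$
\begin{equation}
ku_k(t)=\log\nu(t_1).
\end{equation}

Let $A_1$ be a matrix whose first $k$ columns are the $v_i$, and whose other columns
form a basis of $P^\sharp$. We choose it to depend smoothly on $t_1$, which we
confine to a compact neighborhood of $t_0$ in $R_k$. With $0<\delta\le1$ let
$A=A_1\diag(I_k,\delta I_{r-k})$. We claim that if $\delta$ is small enough,
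independently of $t_1$, then
\begin{equation}
N_F(s,A)=F^{(k)}(v_1\wedge\dots\wedge v_k).
\end{equation}
This is obvious if $k=r$. Otherwise, for an $(r-k)\times k$ matrix $Z$ let
$\omega_Z$ be the exterior product of the columns of $\binom{I_k}Z$, and let
$\phi(Z)=F_s^{(k)}\big((\Lambda^kA_1)\omega_Z\big)$. Write $|\omega_Z|^2=1+\mu(Z)$.
Here $\mu(Z)$ is the sum of the squared moduli of the minors of $Z$ of all positive
orders, so that
\[
\mu(Z)\ge|Z|^2,\qquad\mu(\delta Z)\le\delta^2\mu(Z).
\]
Formula (5.3), with
$X=A_1\left(\begin{smallmatrix}0&0\\Z&0\end{smallmatrix}\right)A_1^{-1}$, shows that
$0$ is a critical point of $\phi$. Hence there is a constant $C$, independent of
$t_1$, such that
\[
\phi(Z)^2\le\phi(0)^2\big(1+C\mu(Z)\big)\qquad\text{for all }Z.
\]
Indeed, for $|Z|\le1$ this follows from Taylor's formula. For $|Z|\ge1$ it holds
because $\phi(Z)/|\omega_Z|$ is bounded and $|\omega_Z|^2\le2\mu(Z)$. If
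$C\delta^2\le1$, we conclude that
\[
F_s^{(k)}\big((\Lambda^kA)\omega_Z\big)=\phi(\delta Z)\le\phi(0)|\omega_Z|,
\]
with equality at $Z=0$. Since the multiples of the $\omega_Z$ are dense among
decomposable $k$-vectors, (5.5) is proved.

Fix such a $\delta$, and construct $B$ in the same manner out of $G$, the $w_i$, and
$Q^\sharp$. Then $\tau=(A\otimes B)^{-1}t$ is a block matrix $\diag(I_k,\tau_2)$,
whose second block may be empty. As $t\to t_0$, we have $t_2\to0$ and so
$\tau_2\to0$. Thus $D_k(\tau)=1$ for $t$ near $t_0$, and
\begin{equation}
\psi_k(t,A,B)=\log\nu(t_1).
\end{equation}

To see that this is the least value of $\psi_k(t,\cdot,\cdot)$ we use convexity, in
the manner of Kempf and Ness \cite{KN79}. By polar decomposition, any element of
$\Gamma$ is, up to a right factor in $K$, of the form $(Ae^X,Be^Y)$ with self adjoint
$X,Y$. The function
\[
\chi(\zeta)=\psi_k\big(t,Ae^{\zeta X},Be^{\zeta Y}\big),\qquad\zeta\in\bC,
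\]
is subharmonic and depends only on $\re\zeta$. Therefore it is convex on $\bR$. Let
$X_{11},Y_{11}$ denote the upper left $k\times k$ blocks of $X,Y$. Since
$A^{-1}\Pi A=\diag(I_k,0)$, from (5.3) and (5.5) we obtain, as $\var\to0$,
\begin{align*}
\log N_F(s,Ae^{\var X})
&\ge\log F_s^{(k)}\big(Ae^{\var X}e_1\wedge\dots\wedge Ae^{\var X}e_k\big)\\
&=\log N_F(s,A)+\var\tr X_{11}+O(\var^2).
\end{align*}
There is a similar estimate for $N_G$. Next, $D_k$ dominates the modulus of the
upper left $k\times k$ minor. As $\tau$ is block diagonal, the upper left block of
$e^{-\var X}\tau e^{-\var Y^{\mathsf T}}$ is
$I_k-\var(X_{11}+Y_{11}^{\mathsf T})+O(\var^2)$, whence
\[
\log D_k\big(e^{-\var X}\tau e^{-\var Y^{\mathsf T}}\big)
\ge-\var\tr X_{11}-\var\tr Y_{11}+O(\var^2).
\]
When we add the three estimates, the linear terms cancel:
$\chi(\var)\ge\chi(0)+O(\var^2)$. But for $0<\var<1$ convexity gives
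$\chi(1)-\chi(0)\ge\big(\chi(\var)-\chi(0)\big)/\var$. Letting $\var\to0$ we find
$\chi(1)\ge\chi(0)$. Together with (5.6) this proves (5.4).
\end{proof}

\section{Proof of Theorem 2.1}

Let $F,G$ be the given metrics, $\rho$ the exhaustion function, and $m=\min(r,q)$.
Functions on $S$ will also be viewed as functions on $E\otimes E'$. Fix smooth
hermitian metrics on $E$ and $E'$, compute singular values with respect to them, and
set $d_k=k^{-1}\log D_k$. By Lemma 5.1 there is a continuous $b:S\to[0,\infty)$ such
that
\begin{equation}
d_k-b\le u_k\le d_k+b,\qquad k=1,\dots,m.
\end{equation}
The set $\Sigma=\{d_1=0\}$ projects properly to $S$, and on it $d_k\le0$ for all
$k$. By Lemma 5.2, $u_k$ is smooth on an open set $\Omega_k\supset R_k$.

We define smooth plurisubharmonic functions $c_1,\dots,c_m$ on $S$ recursively,
starting with $c_1=0$. Given $c_k$, consider the closed subset
\[
L_k=\{t\in\Sigma\setminus\Omega_k:\ d_k(t)\ge-c_k-2b-2\}
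\]
of $\Sigma$. Its elements have rank at least $k$, since $d_k$ is finite there, and in
fact greater than $k$, since they are not in $\Omega_k$. In particular
$L_m=\emptyset$. If $k<m$, then $d_{k+1}$ is finite and continuous on $L_k$, hence
bounded below over each compact subset of $S$. We can therefore take for $c_{k+1}$ a
smooth, convex, increasing function of $\rho$ so large that
\begin{equation}
d_{k+1}+c_{k+1}>c_k+2b+2\qquad\text{on }L_k.
\end{equation}
(When $S$ is compact, constants $c_k$ will do.)

Say that the index $k$ is relevant at $t\in\Sigma$ if
$u_k+c_k\ge\max_j(u_j+c_j)-2$ at $t$. We claim that then $t\in\Omega_k$. Indeed,
comparison with $j=1$ and (6.1) give $d_k(t)\ge-c_k-2b-2$. If $t$ were not in
$\Omega_k$, it would be in $L_k$, and so $k<m$. But then at $t$, by (6.1) and (6.2),
\[
u_{k+1}+c_{k+1}>c_k+b+2\ge u_k+c_k+2,
\]
and $k$ would not be relevant.

Let $M$ be the regularized maximum of \cite[I.5.18]{D12}, with all parameters equal
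to $1$. It is smooth, convex, and increasing in each variable, commutes with adding
the same constant to all variables, and satisfies $\max\le M\le\max+1$. A variable
that is at least $2$ below the largest one can be omitted without changing the
value. This also makes sense of $M$ when some variables are $-\infty$. Away from the
zero section put
\[
u=M(u_1+c_1,\dots,u_m+c_m).
\]
This function is finite and plurisubharmonic, and
$u(\lambda t)=u(t)+\log|\lambda|$.

Consider a point $t\in\Sigma$. The functions $u_k+c_k$ with $k$ relevant at $t$ are
smooth near $t$, and the maximum at $t$ is attained by one of them. The others are
upper semicontinuous, so in a neighborhood of $t$ they stay more than $2$ below that
one, and can be omitted. Hence $u$ is smooth near $\Sigma$ and, by homogeneity,
everywhere off the zero section. Thus $H=e^u$, extended by $0$, is a smooth
seminegative Finsler metric on $E\otimes E'$.

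Suppose now that $F$ is negative. Each point of $S$ has a neighborhood, with
coordinates $z$, over which $e^{-\delta|z|^2}F$ is still seminegative for some
$\delta>0$. Replacing $F$ by this metric changes each $u_k$ to $u_k-\delta|z|^2$. It
follows that $u-\delta|z|^2$ is plurisubharmonic, and
\begin{equation}
i\partial\bar\partial H^2\ge2\delta H^2\,i\partial\bar\partial|z|^2.
\end{equation}
Choose smooth real functions $\theta_1,\theta_2,\dots$ on $S$ without common zero,
whose supports are compact and form a locally finite family. We arrange that each
support lies in a neighborhood as above, over which $E\otimes E'$ has been
trivialized. Let $|t|_j$ be the Euclidean norm in the $j$th trivialization. By the
Cauchy--Schwarz inequality, over the support of $\theta_j$
\[
i\partial\bar\partial\big(\theta_j^2|t|_j^2\big)\ge
\tfrac12\theta_j^2\,i\partial\bar\partial|t|_j^2-C_j|t|_j^2\,i\partial\bar\partial|z|^2.
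\]
In view of (6.3) there are $\var_j>0$ such that
$\var_jC_j|t|_j^2\,i\partial\bar\partial|z|^2\le2^{-j-1}i\partial\bar\partial H^2$
there. The metric $\tilde H$ defined by
$\tilde H^2=H^2+\sum_j\var_j\theta_j^2|t|_j^2$ then satisfies
\[
2i\partial\bar\partial\tilde H^2\ge i\partial\bar\partial H^2
+\sum_j\var_j\theta_j^2\,i\partial\bar\partial|t|_j^2
\]
off the zero section. All terms on the right are semipositive. The first is positive
on vectors not tangent to the fibers, and the sum is positive on nonzero vectors
tangent to the fibers. So $\tilde H$ is negative. \qed

\section{Proof of Theorem 2.4}

That a fiberwise construction which preserves the sign of curvature must be
monotone, by the maximum principle, is an argument of Lempert
\cite[section 4]{L26}. With continuous metrics it takes the following form.

\begin{lem}
If $T$ is admissible, and $f_1\le f_2$, $g_1\le g_2$ are metrics in its class, then
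$T(f_1,g_1)\le T(f_2,g_2)$.
\end{lem}

\begin{proof}
Over the disc $|z|<2$ the metrics $F_z=\max(f_1,|z|f_2)$ and $G_z=\max(g_1,|z|g_2)$
are seminegative, and on each fiber they belong to the class. The subharmonic
function $z\mapsto T(F_z,G_z)(t)$ equals $T(f_1,g_1)(t)$ at $0$ and $T(f_2,g_2)(t)$
on the unit circle.
\end{proof}

\begin{proof}[Proof of Theorem 2.4]
Part (a) is Lemma 7.1 applied to hermitian majorants $f_2,g_2$. By Theorem 2.3 it
implies
\begin{equation}
T(f,g)(v\otimes w)\le f(v)g(w).
\end{equation}

For (b), let $r=q\ge7$, and suppose $T(f,g)$ is convex whenever $f,g$ are. Given a
unit row vector $\xi\in\bC^r$ and $U\in\U(r)$, let $p(\xi,U)=\max_i|\xi Ue_i|$; note
that $r^{-1/2}\le p\le1$. With the Haar probability measure,
\[
\int_{\U(r)}p(\xi,U)^2\,dU=\frac{\sigma_r}r,\qquad\text{where}\quad
\sigma_r=1+\frac12+\dots+\frac1r.
\]
To see this, note that the numbers $|\xi Ue_i|^2$ are jointly distributed as
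$\eta_i/\sum_j\eta_j$, with independent exponential variables $\eta_i$ of mean $1$.
These ratios are independent of $\sum_j\eta_j$, whose mean is $r$, while the mean of
$\max_i\eta_i$ is $\sigma_r$. Now $\sigma_7=363/140<\sqrt7$, and by induction
$\sigma_r<\sqrt r$ for all $r\ge7$. Fix $c>0$ so that
\begin{equation}
\sigma_r/r<c^2<1/\sqrt r.
\end{equation}

The functions $p(\xi,\cdot)^2$ are equicontinuous. Hence there is a finitely
supported probability measure on $\U(r)$ that gives them integrals uniformly close
to $\sigma_r/r$. Let a loop rest at the points of its support for the corresponding
times, and move quickly in between. In this way we obtain a continuous map
$z\mapsto U(z)\in\U(r)$ of the unit circle such that for every $\xi$ the mean of
$p(\xi,U(z))^2$ is at most $c^2$.

Let $a_\xi$ be the harmonic extension of $\log p(\xi,U(z))$ to the unit disc. Then
$a_\xi(z)$ is jointly continuous for $|\xi|=1$, $|z|\le1$, and $a_\xi(0)\le\log c$ by
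Jensen's inequality. Define
\[
F_z(v)=\max_{|\xi|=1}|\xi v|\,e^{-a_\xi(z)},\qquad
G_z(w)=F_z(\bar w)=\max_{|\xi|=1}|\bar\xi w|\,e^{-a_\xi(z)}.
\]
These are convex metrics, continuous over the closed disc and seminegative over the
open disc. They satisfy $F_0,G_0\ge|\ |/c$, and $F_z(U(z)e_i)\le1$ when $|z|=1$.

The tensor $t=\sum_ie_i\otimes e_i$ can be written $\sum_iUe_i\otimes\overline{Ue_i}$
with any unitary $U$. Therefore convexity and (7.1) give, for $|z|=1$ and $0<R<1$,
\[
T(F_{Rz},G_{Rz})(t)\le\sum_{i=1}^rF_{Rz}\big(U(z)e_i\big)^2.
\]
As $R\to1$, the right hand side is at most $r+o(1)$, uniformly in $z$. By the
maximum principle $T(F_0,G_0)(t)\le r$. On the other hand, by Lemma 7.1
\[
T(F_0,G_0)(t)\ge|t|/c^2=\sqrt r/c^2,
\]
which by (7.2) exceeds $r$. This contradiction proves (b).
\end{proof}

\end{document}
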